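\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\MM{\mathbb{M}}
\def\TT{\mathbb{T}}
\def\Sph{\mathbb{S}}
\def\eps{\varepsilon}
\def\wto{\rightharpoonup}
\def\Z{\mathcal{Z}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\def\id{{\rm id}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Relaxation without orientation reversal]{Relaxation theorems in nonlinear elasticity without orientation reversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the relaxation of elastic energies that forbid orientation reversal and blow up as the determinant tends to zero, with no polyconvexity assumption on the energy or its envelope. The results cover every submultiplicative singularity in dimension two, mild singularities in every dimension, and strong singularities in dimension three. For non-interpenetrating deformations in dimension three, every submultiplicative singularity is allowed. The main step is a cut-off that keeps the determinant positive.
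\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction} Let $2\leq N\leq p<+\infty$ and let $\Omega\subset\RR^N$ be a bounded open set with Lipschitz boundary. We write $\MM$ for the space of real $N\times N$ matrices, with the operator norm, and $\MM_+:=\{\xi\in\MM:\det\xi>0\}$. We study the energy
$$
I(u):=\int_\Omega W(\nabla u(x))dx,\qquad u\in W^{1,p}(\Omega;\RR^N),
$$
under the two basic requirements of nonlinear elasticity:
\begin{equation}\label{sDC}
W(\xi)=+\infty\hbox{ if }\det\xi\leq0,\qquad W(\xi)\to+\infty\hbox{ as }\det\xi\to0^+.
\end{equation}
The relaxation theorems of Anza Hafsa and Mandallena \cite{AM08} allow the second requirement but not the first. Here both are imposed.

Growth is measured by a {\em gauge}, i.e., a function $\Phi:\MM\to[1,+\infty]$, finite exactly on $\MM_+$, such that:
\begin{itemize}
\item[(G$_1$)] {\em on $\MM_+$, $\Phi(\xi)=F(\xi,\cof\xi,\det\xi)$ with $F:\MM\times\MM\times]0,+\infty[\to\RR$ convex;}
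\item[(G$_2$)] {\em $\Phi(\xi\zeta)\leq c\,\Phi(\xi)\Phi(\zeta)$ for all $\xi,\zeta\in\MM_+$;}
\item[(G$_3$)] {\em $\Phi(\xi)\geq|\xi|^p$, and $\inf\{\Phi(\xi):\det\xi\leq\delta\}\to+\infty$ as $\delta\to0^+$.}
\end{itemize}
Throughout the paper, $W:\MM\to[0,+\infty]$ is continuous on $\MM_+$ and
\begin{equation}\label{growth}
c^{-1}\Phi-c\leq W\leq c\,\Phi
\end{equation}
for some gauge $\Phi$ and some $c>0$. Thus (\ref{sDC}) holds. No convexity or invariance property is required of $W$. For $N\geq3$ we use one of the following conditions:
\begin{itemize}
\item[(C$_1$)] {\em there is $0<s<\frac{p}{(N-1)p-N}$ such that $\Phi(\xi)\leq c(|\xi|^p+(\det\xi)^{-s})$ for all $\xi\in\MM_+$ with $|\cof\xi|\leq1$;}
\item[(C$_2$)] {\em $|\cof\xi|^2/\det\xi\leq c\,\Phi(\xi)$ for all $\xi\in\MM_+$.}
\end{itemize}

With $Y:=]0,1[^N$, put
$$
\Z_pW(\xi):=\inf\left\{\int_YW(\xi+\nabla\phi)dy:\phi\in W^{1,p}_0(Y;\RR^N)\right\},\quad \Z_pI(u):=\int_\Omega\Z_pW(\nabla u)dx.
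$$
Following \cite{BM}, $W$ is called $W^{1,p}$-quasiconvex if $\Z_pW=W$. For $g\in W^{1,p}(\Omega;\RR^N)$ let $W^{1,p}_g:=g+W^{1,p}_0(\Omega;\RR^N)$, and let ``$\wto$'' denote weak convergence in $W^{1,p}$. We are interested in three assertions:
\begin{itemize}
\item[(R$_1$)] {\em for every $g$ and every $u\in W^{1,p}_g$,
$$
\inf\Big\{\liminf_{n\to+\infty}I(u_n):W^{1,p}_g\ni u_n\wto u\Big\}=\Z_pI(u);
$$}
\item[(R$_2$)] {\em $I$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\RR^N)$ if and only if $W$ is $W^{1,p}$-quasiconvex;}
\item[(R$_3$)] {\em if $I(g)<+\infty$, then $\inf_{W^{1,p}_g}I=\min_{W^{1,p}_g}\Z_pI$, and the minimizers of $\Z_pI$ are exactly the weak limits of minimizing sequences for $I$.}
\end{itemize}

\begin{theorem}[$N=2$]\label{T2}
For every gauge, {\rm(R$_1$)}, {\rm(R$_2$)} and {\rm(R$_3$)} are true.
\end{theorem}
\begin{theorem}[$N\geq3$]\label{TN}
Under {\rm(C$_1$)}, {\rm(R$_1$)}, {\rm(R$_2$)} and {\rm(R$_3$)} are true.
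\end{theorem}
\begin{theorem}[$N=3$, $p>3$]\label{T3}
Under {\rm(C$_2$)}, {\rm(R$_1$)}, {\rm(R$_2$)} and {\rm(R$_3$)} are true.
\end{theorem}

In dimension three, neither (C$_1$) nor (C$_2$) is needed if interpenetration is excluded. For $p>3$, let $\A_g$ be the set of those $u\in W^{1,p}_g$ which are locally uniform limits of continuous injective maps $\Omega\to\RR^3$. For a bounded open set $D$, let $\A_0(D)$ be the set of those $h\in\id+W^{1,p}_0(D;\RR^3)$ which, extended by the identity, are uniform limits of homeomorphisms of $\RR^3$ equal to the identity outside $D$. Put
$$
\Z^\A_pW(\xi):=\inf\left\{\int_YW(\xi\nabla h)dy:h\in\A_0(Y)\right\}.
$$

\begin{theorem}[$N=3$, $p>3$]\label{TA}
For every gauge, every $g$ and every $u\in\A_g$,
$$
\inf\Big\{\liminf_{n\to+\infty}I(u_n):\A_g\ni u_n\wto u\Big\}=\int_\Omega\Z^\A_pW(\nabla u)dx.
$$
In particular, if $W$ is $W^{1,p}$-quasiconvex and $\A_g\neq\emptyset$, then $I$ has a minimizer in $\A_g$.
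\end{theorem}

The model gauges are
$$
\Phi(\xi)=1+|\xi|^p+\kappa|\cof\xi|^q+\theta(\det\xi),\qquad\kappa\in\{0,1\},\quad q\geq1,
$$
where $\theta:]0,+\infty[\to[0,+\infty[$ is convex, $\theta(0^+)=+\infty$ and $\theta(ab)\leq c(1+\theta(a))(1+\theta(b))$. Theorems \ref{T2} and \ref{TA} apply to all of them. Theorem \ref{TN} applies in every dimension to the usual logarithmic singularity. For $N=3$ and $\theta(t)=t^{-s}$, (C$_1$) holds if $s<p/(2p-3)$. By Young's inequality, (C$_2$) holds if $4/p+1/s\leq1$, and also if $\kappa=1$ and $2/q+1/s\leq1$.

\begin{remark}
Two questions are left open. First, we do not prove (R$_1$) for all gauges when $N\geq3$. For $N=3$, $\kappa=0$ and $\theta(t)=t^{-s}$, the missing range is $s\geq p/(2p-3)$ together with $4/p+1/s>1$. When $p>3$ this range is covered only within $\A_g$. Second, we do not know whether Lipschitz maps $\phi$ always suffice in the definition of $\Z_pW$. They do if the envelope they define is polyconvex, by Jensen's inequality. By (R$_1$), no density other than $\Z_pW$ can represent the relaxed functional.
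\end{remark}

\subsection{Outline of the paper} Let $B_r$ be the open ball of radius $r$ centered at the origin, and let $A:=B_{10}\setminus\overline{B}_1$. Everything is reduced to the following filling property of the gauge.
\begin{itemize}
\item[(F)] {\em For each $E>0$ there is $C_E$ with the following property. If $v\in W^{1,p}(A;\RR^N)$ satisfies
\begin{equation}\label{data}
|v-\id|\leq\tfrac12\quad\hbox{and}\quad\int_A\Phi(\nabla v)dx\leq E,
\end{equation}
then there is $H\in W^{1,p}(B_{10};\RR^N)$ such that $H=v$ outside $B_9$, $H(B_9)\subset B_{10}$ and $\int_{B_{10}}\Phi(\nabla H)dx\leq C_E$.}
\end{itemize}
The dependence of $C_E$ on $E$ is arbitrary. Our central result is the following.

\begin{theorem}\label{Central}
Assume {\rm(F)}. Then $\Z_pI(u)\leq\liminf_nI(u_n)$ whenever $u_n\wto u$, and {\rm(R$_1$)}, {\rm(R$_2$)} and {\rm(R$_3$)} are true.
\end{theorem}

Property (F) is established in Section 4:
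\begin{proposition}[$N=2$]\label{P2}
Every gauge satisfies {\rm(F)}.
\end{proposition}
\begin{proposition}[$N\geq3$]\label{PN}
{\rm(C$_1$)} implies {\rm(F)}.
\end{proposition}
\begin{proposition}[$N=3$, $p>3$]\label{P3}
{\rm(C$_2$)} implies {\rm(F)}.
\end{proposition}

Theorem \ref{Central} rests on the next two propositions. In the second one, $D\Subset B_1$ is a fixed domain whose boundary is a smoothly embedded $(N-1)$-torus (a disc if $N=2$).

\begin{proposition}\label{Recovery}
For every $u\in W^{1,p}(\Omega;\RR^N)$ there are $u_n\in W^{1,p}_u$ such that $u_n\wto u$ and $\limsup_nI(u_n)\leq\Z_pI(u)$.
\end{proposition}

\begin{proposition}\label{Cutoff}
Assume {\rm(F)}. Let $v_n\in W^{1,p}(B_1;\RR^N)$ converge to $\id$ in $L^p$, and suppose that, for some $E$ and all compact $K\subset B_1$,
$$
\limsup_{n\to+\infty}\int_K\Phi(\nabla v_n)dx\leq E|K|.
$$
Then, given $\delta>0$, for all large $n$ there is $w_n\in\id+W^{1,p}_0(D;\RR^N)$ with
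$$
\int_{D\cap\{w_n\neq v_n\}}\Phi(\nabla w_n)dx\leq\delta.
$$
\end{proposition}

Relaxation under (\ref{sDC}) is posed as an open problem in \cite[Sect. 2.1]{AM12}, where the isotropy assumption of \cite{AM08} is also shown to be unnecessary. The closest earlier result is due to Conti and Dolzmann \cite{CD}. For the model gauges with $\kappa=0$ they proved an upper bound, and they identified the relaxation for $p\geq N$ {\em provided that the quasiconvex envelope is polyconvex}. They pointed out that a cut-off preserving the determinant constraint was not known. Proposition \ref{Cutoff} is such a cut-off. Earlier ones concern planar bi-Lipschitz maps \cite{BKr} and planar quasiconformal maps \cite{BKa}. Lower semicontinuity for singular planar energies is proved in \cite{AFGKK} under a strengthening of quasiconvexity. For $p<N$ the constraint is not weakly closed and the problem is of a different nature \cite{KRW}. Within our growth classes, (R$_2$) answers the question of Ball and Murat \cite{BM} on the sufficiency of $W^{1,p}$-quasiconvexity, and (R$_3$) answers the $W^{1,p}$-quasiconvex form of Problem 1 in \cite{Ball02}.

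Several ideas are borrowed. Proposition \ref{Recovery} adapts the composition with a generic translation of \cite{CD}. The lower bound uses the blow-up method of \cite{FM}. Lifting a map through an immersion of a punctured manifold and then filling the punctures is Kirby's torus trick \cite{Kirby}. Doing so with bounded geometry at all scales goes back to Sullivan \cite{Sullivan}. Step 3 of Lemma \ref{Spheres} is a quantitative form of Brown's proof of the Schoenflies theorem \cite{Brown}.

Section 2 collects the tools. Section 3 contains the proofs of Propositions \ref{Recovery} and \ref{Cutoff} and of Theorem \ref{Central}. Section 4 deals with (F), and Section 5 with Theorem \ref{TA}.

\subsection{Proof of Theorems \ref{T2}, \ref{TN} and \ref{T3}} Combine Theorem \ref{Central} with Propositions \ref{P2}, \ref{PN} and \ref{P3}, respectively.\hfill$\square$

\section{Preliminaries}

The letters $c$ and $C$ denote positive constants which may change from line to line. By (G$_1$), $\Phi$ is continuous on $\MM_+$. Hence (G$_2$) gives $\Phi(P\xi Q)\leq C\Phi(\xi)$ when $P$ and $Q$ range over a compact subset of $\MM_+$. By polar decomposition, any $\xi\in\MM_+$ is a product of $O(\log(|\xi|+|\xi^{-1}|))$ matrices from a fixed compact subset of $\MM_+$, so that
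\begin{equation}\label{poly}
\Phi(\xi)\leq C(|\xi|+|\xi^{-1}|)^C.
\end{equation}

\begin{theorem}[\cite{VG}; see \cite{Sverak} and {\cite[Chapter 5]{FG}}]\label{Cont}
If $v\in W^{1,N}(B_R;\RR^N)$ and $\det\nabla v>0$ a.e., then $v$ has a continuous representative, and
$$
(\osc_{B_r}v)^N\log(R/r)\leq C_N\int_{B_R}|\nabla v|^Ndx\qquad(0<r<R).
$$
\end{theorem}
Maps of finite energy will always be identified with this representative.

\begin{lemma}\label{Max}
Let $\omega$ be bounded and open, and let $v\in W^{1,N}(\omega;\RR^N)\cap C(\overline\omega;\RR^N)$ satisfy $\det\nabla v>0$ a.e. If $v\neq0$ on $\overline\omega$ and $|v|=r$ on $\partial\omega$ for a constant $r$, then $\omega=\emptyset$.
\end{lemma}
\begin{proof}
The map $\tilde v:=rv/|v|$ has zero Jacobian and $v-\tilde v\in W^{1,N}_0(\omega;\RR^N)$. Therefore $\int_\omega\det\nabla v=\int_\omega\det\nabla\tilde v=0$.
\end{proof}

\begin{lemma}\label{Zprop}
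In the definition of $\Z_pW$, the integral over $Y$ may be replaced by the mean over any bounded open set with negligible boundary. Moreover, $c^{-1}\Phi-c\leq\Z_pW\leq W$, and $\Z_pW$ is upper semicontinuous on $\MM_+$.
\end{lemma}
\begin{proof}
For the first statement, fill one set with rescaled copies of the other by Vitali's theorem. Since $p\geq N$, the minors of $\xi+\nabla\phi$ have mean values equal to the minors of $\xi$. So $\Z_pW=+\infty$ outside $\MM_+$, and the lower bound on $\MM_+$ follows from (G$_1$) and Jensen's inequality. Finally, on $\MM_+$, $\Z_pW$ is the infimum of the functions $\xi\mapsto\int_YW(\xi\nabla h)$ over all $h\in\id+W^{1,p}_0(Y;\RR^N)$ with $\Phi(\nabla h)\in L^1$. These functions are continuous by (G$_2$) and dominated convergence.
\end{proof}

We use the $h$-principle for immersions in the following form.

\begin{theorem}[\cite{Hirsch}; see {\cite[Theorem 7.2.1]{EM}}]\label{hp}
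Let $V$ and $V'$ be $N$-manifolds, let $K\subset V$ be a compact polyhedron of dimension at most $N-1$, and let $K_0\subset K$ be a subpolyhedron. Let $f:V\to V'$ be continuous and covered by a fibrewise isomorphism $F:TV\to TV'$, with $F=df$ near $K_0$. Then there is an immersion $f_1$ of a neighborhood of $K$ into $V'$ which equals $f$ near $K_0$, is as $C^0$-close to $f$ as desired, and whose differential is homotopic to $F$ through fibrewise isomorphisms.
\end{theorem}

The next result is needed only for Theorems \ref{T3} and \ref{TA}. A closed surface in a triangulated $3$-manifold is {\em normal} if it meets each tetrahedron in disjoint {\em normal discs}. These are triangles separating one vertex from the other three, and quadrilaterals separating two vertices from the other two.

\begin{theorem}\label{Normal}
Let $\M\subset\RR^3$ be a compact connected $3$-manifold, triangulated with $t$ tetrahedra, such that $\pi_2(\M)\neq0$. Then $\M$ contains a normal sphere which bounds no ball in $\M$ and consists of at most $2^{Ct}$ normal discs, where $C$ is an absolute constant.
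\end{theorem}
Indeed, the sphere theorem \cite[Chapter 4]{Hempel} gives an embedded sphere bounding no ball. As $\M$ contains no projective plane, one such sphere is a fundamental normal surface (\cite{Schubert}; see \cite[Sect. 4.1]{Matveev}). Fundamental surfaces satisfy the stated bound \cite[Sect. 6]{HLP}.

\section{Proof of Propositions \ref{Recovery} and \ref{Cutoff} and Theorem \ref{Central}}

\subsection{Proof of Proposition \ref{Recovery}} We may assume that $\Z_pI(u)<+\infty$. Then $\Phi(\nabla u)\in L^1(\Omega)$ by Lemma \ref{Zprop}. Fix $\eta\in]0,1[$. Let $x_0$ be a Lebesgue point of $\nabla u$, $\Phi(\nabla u)$ and $\Z_pW(\nabla u)$, with $\xi:=\nabla u(x_0)\in\MM_+$. Choose $h\in\id+W^{1,p}_0(B_1;\RR^N)$ such that
$$
\int_{B_1}W(\xi\nabla h)dy\leq|B_1|(\Z_pW(\xi)+\eta).
$$
Then $\Phi(\nabla h)\in L^1$. Extended by the identity, $h$ is continuous, and Lemma \ref{Max} applied to $\{y\in B_1:|h(y)|>1\}$ shows that $h(\overline B_1)\subset\overline B_1$.

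For small $r$ put $u_r(y):=(u(x_0+ry)-u(x_0))/r$ and $z_{r,a}(y):=u_r(a+h(y))$, where $a,y\in B_1$. For every Borel function $f\geq0$, Fubini's theorem gives
\begin{equation}\label{Fub}
\int_{B_1}\int_{B_1}f(a+h(y))\Phi(\nabla h(y))dy\,da\leq\|f\|_{L^1(B_2)}\|\Phi(\nabla h)\|_{L^1(B_1)}.
\end{equation}
Approximate $u_r$ in $W^{1,p}(B_2)$ by smooth maps and apply (\ref{Fub}) to the $p$-th powers of the errors. It follows that, for a.e. $a$,
$$
z_{r,a}-u_r(a+\cdot)\in W^{1,p}_0(B_1;\RR^N)\quad\hbox{and}\quad\nabla z_{r,a}=\nabla u_r(a+h)\nabla h.
$$
By (\ref{Fub}) again, as $r\to0$ the function $(a,y)\mapsto W(\nabla z_{r,a}(y))$ converges in measure to $W(\xi\nabla h(y))$. It is bounded by $C\Phi(\nabla u_r(a+h(y)))\Phi(\nabla h(y))$, which converges in $L^1(B_1\times B_1)$. Hence it converges in $L^1$ too.

Scaling back, for every small $r$ we obtain a closed ball $\beta\subset\Omega$ of radius $r$ containing $x_0$, and a map $z$ equal to $u$ on $\partial\beta$, such that
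$$
\int_\beta W(\nabla z)dx\leq\int_\beta\big(\Z_pW(\nabla u)+3\eta\big)dx.
$$
By Vitali's theorem, countably many disjoint such balls, of radii less than $\eta$, cover almost all of $\Omega$. Replacing $u$ by $z$ on each of them gives $u_\eta\in W^{1,p}_u$ with $I(u_\eta)\leq\Z_pI(u)+3\eta|\Omega|$. The $u_\eta$ are bounded in $W^{1,p}$, and Poincar\'e's inequality on each ball gives $\|u_\eta-u\|_{L^p}\leq C\eta$. Let $\eta\to0$.\hfill$\square$

\subsection{Proof of Proposition \ref{Cutoff}} Write $x=(x',t)\in\RR^{N-1}\times\RR$ and $\TT:=\RR^{N-1}/\ZZ^{N-1}$. Let $\mathcal Q$ be the family of the cubes
$$
2^{-j}\big((z,1)+[0,1]^N\big)\quad\hbox{and}\quad(z,2)+[0,1]^N\qquad(z\in\ZZ^{N-1},\ j\geq0).
$$
They tile $\RR^{N-1}\times]0,3]$. The side of $Q\in\mathcal Q$ is denoted by $\ell=\ell_Q$. The following lemma gives a map, at bounded distance from the identity, which magnifies a neighborhood of each $\partial Q$ to unit size.

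\begin{lemma}\label{Imm}
There are $\varkappa\in]0,\frac14[$, $C>0$ and a smooth bounded map $\sigma:\RR^{N-1}\times]0,+\infty[\to\RR^N$, $\ZZ^{N-1}$-periodic in $x'$ and zero for $t\geq3-2\varkappa$, such that $\iota:=\id+\sigma$ satisfies
\begin{equation}\label{iota}
\det\nabla\iota(x)>0,\qquad\ell|\nabla\iota(x)|+\ell^{-1}|\nabla\iota(x)^{-1}|+\ell^2|\nabla^2\iota(x)|\leq C
\end{equation}
whenever $Q\in\mathcal Q$ and $\dist(x,\partial Q)\leq2\varkappa\ell$.
\end{lemma}

\noindent{\em Proof of Lemma {\rm\ref{Imm}}.} For $i=1,2$ let $K_i\subset\TT\times[i,i+1]$ be the image of $(0,i)+\partial[0,1]^N$. It is an $(N-1)$-dimensional polyhedron containing $\TT\times\{i,i+1\}$.

By Theorem \ref{hp} there is an immersion $e$ of a neighborhood of $\TT\times\{0\}$ into $\RR^N$ such that $\nabla e$ is homotopic in $\MM_+$ to the identity matrix $I_N$. Prescribe
$$
b(x):=e(2x',2t-2)\hbox{ near }\TT\times\{1\},\qquad b(x):=e(x',t-2)\hbox{ near }\TT\times\{2\}.
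$$
Both gradients are homotopic to $I_N$, so they are joined by a continuous $\MM_+$-valued field on $\TT\times[1,2]$. By Theorem \ref{hp} and a cut-off function, $b$ extends to a smooth map on a neighborhood of $\TT\times[1,2]$ with $\det\nabla b>0$ near $K_1$. After multiplying $e$ and $b$ by a large constant, we have
\begin{equation}\label{aI}
\det(aI_N+\nabla b)>0\hbox{ on a compact neighborhood of }K_1,\hbox{ for all }a\in[0,1].
\end{equation}
Set $\sigma(x):=b(2^jx)$ for $2^{-j}\leq t\leq2^{1-j}$ and $j\geq0$. Consecutive formulas agree near the common hyperplane. Since $2^{-j}\nabla\iota(x)=2^{-j}I_N+\nabla b(2^jx)$, (\ref{aI}) gives (\ref{iota}) uniformly in $j$.

Near $\TT\times\{2\}$ the field $I_N+\nabla b$ is homotopic to $I_N$, again by (\ref{aI}). Apply Theorem \ref{hp} with target $\TT\times\RR$, taking for $f$ the identity plus an $\RR^N$-valued function. We get an immersion near $K_2$ which equals $\id+b$ near $\TT\times\{2\}$ and $\id$ near $\TT\times\{3\}$. Being $C^0$-close to $f$, it has the form $\id+\sigma$. Extend $\sigma$ smoothly to $\TT\times[2,3]$, and by zero for $t\geq3$.\hfill$\square$

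\medskip

{\em Step }1. {\em Normalization.} By Theorem \ref{Cont}, $v_n\to\id$ locally uniformly. Fix an orientation-preserving smooth embedding $\gamma:\TT\times[-1,1]\to B_1$ with $\gamma^{-1}(D)=\TT\times]0,1]$. Fix an integer $R\geq5+\sup|\sigma|$, and let $k>2R$ be an integer. For large $n$ define
$$
V_n(x):=k\,(\gamma^{-1}\circ v_n\circ\gamma)(x/k)\quad\hbox{on }\RR^{N-1}\times]-R,R[,
$$
regarded as the identity plus a small $k\ZZ^{N-1}$-periodic map. Then $\eps_n:=\sup|V_n-\id|\to0$. Modulo periods, this slab consists of finitely many unit lattice cubes. So, for large $n$, the integral of $\Phi(\nabla V_n)$ over each of them is at most $CE$. Here and below, constants do not depend on $k$, $n$ or $Q$.

{\em Step }2. {\em Lifting.} Let $N_Q:=\{x:\dist(x,\partial Q)<\varkappa\ell\}$. By (\ref{iota}) and the inverse function theorem, there is $r\in]0,\varkappa[$ such that, for $x\in N_Q$, the map $\iota$ is injective on $B(x,r\ell)$ and the image of this ball contains a ball of fixed radius centered at $\iota(x)$. For large $n$ there is thus a unique $\widetilde V_n(x)\in B(x,r\ell)$ such that
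\begin{equation}\label{lift}
\iota(\widetilde V_n(x))=V_n(\iota(x)),\quad\hbox{and moreover}\quad|\widetilde V_n(x)-x|\leq C\eps_n\ell.
\end{equation}
If $N_Q$ meets $N_{Q'}$, then $\ell_Q$ and $\ell_{Q'}$ are comparable, and the two definitions agree by uniqueness. Near $\{t=3\}$ we have $\widetilde V_n=V_n$.

Locally, $\widetilde V_n$ is the composition of $V_n$ with smooth diffeomorphisms, and
$$
\nabla\widetilde V_n(x)=\big(\ell\nabla\iota(\widetilde V_n(x))\big)^{-1}\,\nabla V_n(\iota(x))\,\big(\ell\nabla\iota(x)\big).
$$
Hence $\Phi(\nabla\widetilde V_n)\leq C\Phi(\nabla V_n)\circ\iota$ on $N_Q$. The set $N_Q$ is covered by a bounded number of balls on which $\iota$ is injective with Jacobian at least $c\ell^{-N}$, and $\iota(N_Q)$ has bounded diameter. Therefore
\begin{equation}\label{frame}
\int_{N_Q}\Phi(\nabla\widetilde V_n)dx\leq CE\ell^N.
\end{equation}

{\em Step }3. {\em Filling.} Fix an orientation-preserving diffeomorphism $\chi:B_{11}\to Y$ with $\chi(B_1)\supset[\varkappa,1-\varkappa]^N$, and let $\chi_Q:B_{11}\to{\rm int}\,Q$ be its rescaled translate. By (\ref{lift}) and (\ref{frame}), for large $n$ all the maps
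\begin{equation}\label{vQ}
v:=\chi_Q^{-1}\circ\widetilde V_n\circ\chi_Q
\end{equation}
are defined on $A$ and satisfy (\ref{data}) with $CE$ in place of $E$. Let $H$ be given by (F), with the same choice for cubes that differ by a period. Redefine $\widetilde V_n$ as $\chi_Q\circ H\circ\chi_Q^{-1}$ on $\chi_Q(B_9)$, and put $\widetilde V_n:=V_n$ for $t\geq3$.

The resulting map is in $W^{1,p}_{\rm loc}$ for $t>0$. It satisfies $|\widetilde V_n(x)-x|\leq Ct$ for $0<t\leq3$, and $\int_Q\Phi(\nabla\widetilde V_n)\leq C'|Q|$ for every $Q\in\mathcal Q$, where $C'$ does not depend on $k$ or $n$. In particular its trace on $\{t=0\}$ is the identity. Undoing Step 1, we obtain $w_n\in\id+W^{1,p}_0(D;\RR^N)$, equal to $v_n$ outside the layer $\gamma(\TT\times]0,3/k])$. The integral of $\Phi(\nabla w_n)$ over this layer is at most $CC'/k$. Choose $k$ so that $CC'/k\leq\delta$.\hfill$\square$

\subsection{Proof of Theorem \ref{Central}} Let $u_n\wto u$. We may assume that $I(u_n)$ has a finite limit and that $W(\nabla u_n)dx$ converges weakly$^*$ in $\Omega$ to a measure $\mu$. Let $a$ be the density of the absolutely continuous part of $\mu$. As $\int_\Omega a\leq\lim_nI(u_n)$, it suffices to show that $\Z_pW(\nabla u)\leq a$ a.e.

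For a.e. $x_0$, with $\xi:=\nabla u(x_0)$, as $r\to0$ the maps $(u(x_0+r\,\cdot)-u(x_0))/r$ converge to $y\mapsto\xi y$ in $L^p(B_2)$, and the measures $r^{-N}\mu(x_0+r\,\cdot)$ converge weakly$^*$ to $a(x_0)dy$. A diagonal argument gives rescalings $\tilde u_n$ of a subsequence of $\{u_n\}$ such that
$$
\tilde u_n\to\xi y\hbox{ in }L^p(B_2),\qquad W(\nabla\tilde u_n)dy\stackrel{*}{\wto}a(x_0)dy\hbox{ in }B_2.
$$
In particular $\Phi(\nabla\tilde u_n)$ is bounded in $L^1(B_1)$. By (G$_3$) there is $\tau>0$ such that, for all $n$, $\det\nabla\tilde u_n\geq\tau$ on at least half of $B_{1/2}$. The Jacobians are positive and, since $p\geq N$, they converge to $\det\xi$ as distributions. Hence $\det\xi>0$.

By (G$_2$) and (\ref{growth}), Proposition \ref{Cutoff} applies to $v_n:=\xi^{-1}\tilde u_n$. Using Lemma \ref{Zprop} we get, for large $n$,
$$
|D|\,\Z_pW(\xi)\leq\int_DW(\xi\nabla w_n)dy\leq\int_DW(\nabla\tilde u_n)dy+C\Phi(\xi)\delta.
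$$
Letting $n\to+\infty$ and then $\delta\to0$ gives $\Z_pW(\xi)\leq a(x_0)$. This proves the lower bound.

Together with Proposition \ref{Recovery}, it gives (R$_1$). It also gives the ``if'' part of (R$_2$). The ``only if'' part follows from Proposition \ref{Recovery} applied to linear maps. Finally, minimizing sequences are bounded in $W^{1,p}$ by (G$_3$), so (R$_3$) follows from the lower bound, Proposition \ref{Recovery} and the inequality $\Z_pI\leq I$.\hfill$\square$

\section{Proof of Propositions \ref{P2}, \ref{PN} and \ref{P3}}

\subsection{Common reductions} In this section $v$ satisfies (\ref{data}). Constants may depend on $E$, but not otherwise on $v$. Define
$$
\rho:=\min\{1,(|v|-3)_+\}\hbox{ on }A,
$$
and extend $\rho$ by $0$ on $\overline B_1$ and by $1$ outside $B_{10}$. Then $\rho$ is continuous, $\rho=0$ on $B_{5/2}$, $\rho=1$ outside $B_{9/2}$, and $\int|\nabla\rho|^p\leq E$. For an exponent $M\geq1$ to be chosen, set
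$$
\lambda(t):=\exp(1-t^{-M})\ \ (0<t\leq1),\quad\lambda(0):=0,\quad U:=\{\rho>0\},\quad O_j:=\{\rho<1/j\}.
$$
The map $\lambda(\rho)v$ collapses the set $\{\rho=0\}$, which contains the hole, to a point. The task is to shrink this set to measure zero in the reference configuration as well.

\begin{lemma}\label{Red}
Let $G:U\to\RR^N$ be injective and locally bi-Lipschitz, with $G=\id$ outside $B_9$ and $|\RR^N\setminus G(U)|=0$. Assume that $\det\nabla G>0$ a.e. and that, for some $C,\eps>0$,
\begin{equation}\label{Gcond}
\Phi\big(\lambda(\rho)(\nabla G)^{-1}\big)\det\nabla G\leq C\lambda(\rho)^\eps\quad\hbox{a.e. in }U.
\end{equation}
Then $H:=(\lambda(\rho)v)\circ G^{-1}$, extended by $0$ on $B_{10}\setminus G(U)$, is as required in {\rm(F)}.
\end{lemma}
\begin{proof}
Clearly $H=v$ outside $B_9$ and $H(B_9)\subset B_{10}$. We have $\nabla(\lambda(\rho)v)=\lambda(\rho)P\nabla v$, where
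$$
P=I_N+M\rho^{-M-1}\frac{v\otimes v}{|v|}\hbox{ on }\{0<\rho<1\},\qquad P=I_N\hbox{ on }\{\rho=1\}.
$$
By (\ref{poly}), $\Phi(P)\leq C\rho^{-C}$. A change of variables, (G$_2$) and (\ref{Gcond}) give
$$
\int_{G(U)\cap B_{10}}\Phi(\nabla H)dx\leq C\int_{U\cap B_{10}}\rho^{-C}\lambda(\rho)^\eps\,\Phi(\nabla v)dx\leq CE.
$$
The set $G(U)$ is open, and for each $\delta>0$ the set $\{|H|\geq\delta\}$ lies in a compact subset of $G(U)$. So the truncations $(\pm H_i-\delta)_+$ of the components of $H$ belong to $W^{1,p}(B_{10})$, with uniformly bounded norms. Letting $\delta\to0$ shows that $H\in W^{1,p}$. Since $B_{10}\setminus G(U)$ is negligible, the proof is complete.
\end{proof}

\begin{lemma}\label{Top}
Each $O_j$ is connected and contains every bounded open set $\omega$ such that $\partial\omega\subset O_j$.
\end{lemma}
\begin{proof}
A component of $O_j$ other than the one containing $B_{5/2}$ has its closure in $A$, and $|v|=3+1/j$ on its boundary. This contradicts Lemma \ref{Max}. Next, $\omega\subset B_{9/2}$, and we can choose $\tau$ with $\max_{\partial\omega}\rho<\tau<1/j$. Then $\omega\cap\{\rho>\tau\}$ is empty by Lemma \ref{Max}.
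\end{proof}

\begin{lemma}\label{Balls}
Suppose that there are $C,\nu\geq1$ and, for each $j\geq1$, an injective locally bi-Lipschitz map $\varphi_j:B_1\to O_j$ such that
\begin{equation}\label{balls}
O_{j+1}\subset\varphi_j(B_{1/2}),\qquad|\nabla\varphi_j|+|(\nabla\varphi_j)^{-1}|\leq\exp(Cj^\nu).
\end{equation}
Then, with $M:=\nu+2$, there is a map $G$ as in Lemma {\rm\ref{Red}}.
\end{lemma}
\begin{proof}
Put $\lambda_j:=\lambda(1/j)$ and $\delta_j:=\lambda_{j+1}/\lambda_j$, so that $\exp(-Cj^{M-1})\leq\delta_j\leq1$. Let $S_j$ be the radial homeomorphism equal to $\delta_j\,\id$ on $B_{1/2}$ and to $\id$ outside $B_{3/4}$, with $|S_j(z)|$ affine in $|z|$ in between. Set $T_j:=\varphi_j\circ S_j\circ\varphi_j^{-1}$ on $\varphi_j(B_1)$ and $T_j:=\id$ elsewhere.

Each $T_j$ is an orientation-preserving bi-Lipschitz homeomorphism of $\RR^N$ which is the identity outside $O_j$. The singular values of $\nabla T_j$ lie between $\exp(\pm Cj^{M-1})$ a.e. in $\RR^N$, and between $\delta_j\exp(\pm Cj^\nu)$ a.e. in $O_{j+1}$.

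Let $G_j:=T_1\circ\dots\circ T_j$. If $x\in O_j$ and $i<j$, then $T_{i+1}\circ\dots\circ T_j(x)\in O_{i+1}$. Since $\delta_1\cdots\delta_{j-1}=\lambda_j$ and $\sum_{i<j}i^\nu\leq j^{M-1}$, the singular values of $\nabla G_j$ lie between $\lambda_j\exp(\pm Cj^{M-1})$ a.e. in $O_j$. In particular $|G_j(O_j)|\to0$.

For $n\geq j$ we have $G_n=G_j$ outside $O_{j+1}$. So $G:=\lim_jG_j$ is well defined, injective and locally bi-Lipschitz on $U$, and $G=\id$ outside $O_1$. The set $\RR^N\setminus G(U)$ lies in every $G_j(O_j)$, hence is negligible. On $O_j\setminus O_{j+1}$ we have $\lambda_{j+1}\leq\lambda(\rho)\leq\lambda_j$. By (\ref{poly}), the left side of (\ref{Gcond}) is there at most
$$
\lambda_j^N\exp(Cj^{M-1})\leq C\lambda_{j+1}\leq C\lambda(\rho).\qedhere
$$
\end{proof}

\subsection{Case \boldmath$N=2$\unboldmath} {\em Proof of Proposition {\rm\ref{P2}}.} By Lemma \ref{Top}, $O_j$ is a simply connected domain. Let $f:B_1\to O_j$ be a conformal map with $f(0)=0$. As $B_{5/2}\subset O_j\subset B_{9/2}$, we have $5/2\leq|f'(0)|\leq9/2$. Extended by $1/j$ outside $B_1$, the function $\rho\circ f$ is continuous and belongs to $W^{1,2}_{\rm loc}(\RR^2)$. By conformal invariance its Dirichlet integral is at most $C$.

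Let $z_0\neq0$ belong to $f^{-1}(O_{j+1})$, which is a connected set containing $0$. Each circle with center $z_0/|z_0|$ and radius between $1-|z_0|$ and $1$ meets both this set and $\partial B_1$. On such a circle the oscillation of $\rho\circ f$ is at least $1/(j(j+1))$. The Cauchy--Schwarz inequality and integration over the radii give
$$
\frac1{j^2(j+1)^2}\log\frac1{1-|z_0|}\leq2\pi\int|\nabla(\rho\circ f)|^2dz\leq C.
$$
So $f^{-1}(O_{j+1})\subset B_{1-d}$ with $d:=\frac12\exp(-Cj^4)$. By Koebe's distortion theorem, $|f'|+|f'|^{-1}\leq Cd^{-3}$ on $B_{1-d/2}$. Let $\varphi_j$ be $f$ composed with the radial map of $B_1$ onto $B_{1-d/2}$ which sends $B_{1/2}$ onto $B_{1-d}$ and is affine in the radius on $[0,\frac12]$ and on $[\frac12,1]$. Then (\ref{balls}) holds with $\nu=4$, and Lemmas \ref{Balls} and \ref{Red} conclude the proof.\hfill$\square$

\subsection{Case \boldmath$N\geq3$\unboldmath} {\em Proof of Proposition {\rm\ref{PN}}.} Here the set $\{\rho=0\}$ is squeezed along parallel lines, and no topological information is used. The bound on $s$ in (C$_1$) is equivalent to $Ns/(1+s)<p/(p-1)$. Choose $\beta$ and $\beta'$ with
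$$
\frac{Ns}{1+s}<\beta<\beta'<\frac p{p-1}.
$$
Take $M:=N+1$ and define
$$
a(x):=\inf_{y\in\RR^N}\big\{\lambda(\rho(y))^\beta+|x-y|\big\}.
$$
This function is $1$-Lipschitz and equals $1$ outside $B_{11/2}$. We claim that
\begin{equation}\label{weight}
c\,\lambda(\rho)^{\beta'}\leq a\leq\lambda(\rho)^\beta.
\end{equation}
For the upper bound take $y=x$. For the lower bound, let $x\in U$ and define $\delta\in]0,1[$ by $\beta(1-\delta)^{-M}=\beta'$. If $\rho(y)\geq(1-\delta)\rho(x)$, then $\lambda(\rho(y))^\beta\geq c\lambda(\rho(x))^{\beta'}$. Otherwise Theorem \ref{Cont} gives $|x-y|\geq c\exp(-C\rho(x)^{-N})$, which is at least $c\lambda(\rho(x))^{\beta'}$ because $M>N$. This proves (\ref{weight}).

Write $x=(x_1,\bar x)$ and fix a smooth $\zeta\geq0$, supported in $]6,7[$, with $\int\zeta=1$. Put
$$
J(x):=a(x)+\zeta(x_1)\int_\RR(1-a(t,\bar x))dt,\qquad G(x):=\Big(x_1+\int_{-\infty}^{x_1}(J(t,\bar x)-1)dt,\ \bar x\Big).
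$$
Then $G$ is Lipschitz, $G=\id$ outside $B_9$, $\det\nabla G=J$ and $a\leq J\leq Ca$. On each line parallel to the first axis, $G$ is a nondecreasing $C^1$ surjection whose derivative vanishes exactly on $\{\rho=0\}$. Hence $G$ is injective and locally bi-Lipschitz on $U$, with $|(\nabla G)^{-1}|\leq C/a$. By Fubini's theorem, $|\RR^N\setminus G(U)|\leq|G(\{\rho=0\})|=0$.

Write $\lambda$ for $\lambda(\rho)$ and let $\Xi:=\lambda(\nabla G)^{-1}$. Then $|\Xi|\leq C\lambda/a$ and $\det\Xi=\lambda^N/J$. Also
$$
|\cof\Xi|=|\Xi^{-1}|\det\Xi\leq C\lambda^{N-1}/a\leq C,
$$
since $\beta'<p/(p-1)<N-1$. Apply (C$_1$) to a fixed small multiple of $\Xi$, and then use (G$_2$) and (\ref{weight}):
$$
\Phi(\Xi)J\leq C\big(\lambda^pa^{1-p}+\lambda^{-Ns}a^{1+s}\big)\leq C\big(\lambda^{p-\beta'(p-1)}+\lambda^{\beta(1+s)-Ns}\big).
$$
Both exponents are positive. Thus (\ref{Gcond}) holds and Lemma \ref{Red} applies.\hfill$\square$

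\subsection{Case \boldmath$N=3$\unboldmath} Assume $p>3$. Let $\Lambda_j$ be the closed middle third of the interval $[3+\frac1{j+1},3+\frac1j]$, and let $\Gamma_j:=\{x\in A:|v(x)|\in\Lambda_j\}$. Consider the following property of $v$:
\begin{itemize}
\item[(S)] {\em for each $j\geq1$, every neighborhood of $\Gamma_j$ contains the image of a continuous map $\Sph^2\to\RR^3\setminus\{0\}$ of nonzero degree about the origin.}
\end{itemize}
It is purely qualitative. Such a property is not expected of every map of finite energy, because Sobolev maps with positive Jacobian can have looped fibers \cite{KO}.

\begin{lemma}\label{Spheres}
If $v$ satisfies {\rm(S)}, then there are maps $\varphi_j$ as in Lemma {\rm\ref{Balls}}, with $C$ and $\nu$ depending only on $E$ and $p$.
\end{lemma}
\begin{proof}
Let $\alpha:=1-3/p$ and $\nu:=6/\alpha$, and fix $j$. In this proof $L$ denotes a quantity of the form $\exp(Cj^\nu)$, where $C$ may increase a finite number of times.

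{\em Step }1. {\em A sphere of controlled complexity.} By Morrey's inequality, $v$ is $\alpha$-H\"older continuous with constant $C$. So there is an integer $k\leq Cj^{2/\alpha}$ such that the $10/k$-neighborhood of $\Gamma_j$ lies in $O_j\setminus O_{j+1}$. Triangulate $\RR^3$ periodically by cutting each cube of the lattice $k^{-1}\ZZ^3$ into six tetrahedra. In the second barycentric subdivision, take the regular neighborhood of the union of the tetrahedra that meet $\Gamma_j$. It is a compact $3$-manifold in $O_j\setminus O_{j+1}$. By (S), one of its components contains a map from $\Sph^2$ of nonzero degree about $0$, and therefore separates $0$ from infinity.

Add to this component all the bounded components of its complement, except the one containing $0$. By Lemma \ref{Top}, the resulting manifold $\M$ still lies in $O_j\setminus O_{j+1}$. It has at most $Ck^3\leq Cj^\nu$ tetrahedra, $\pi_2(\M)\neq0$, and its complement has exactly two components.

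Theorem \ref{Normal} gives a normal sphere $\Sigma\subset\M$ with at most $L$ normal discs which bounds no ball in $\M$. By Alexander's theorem, $\Sigma$ bounds a ball on each side in $\Sph^3=\RR^3\cup\{\infty\}$. Hence it separates the two components of the complement of $\M$.

{\em Step }2. {\em A collar.} Place the intersection points of $\Sigma$ with each edge at equal spacing along that edge. Make each normal triangle flat. Make each normal quadrilateral a union of two flat triangles, with the same diagonal for parallel quadrilaterals.

The plane of each flat triangle strictly separates the vertices of the tetrahedron in the same way as the normal disc does. Hence every edge meeting the disc crosses this plane transversally, in the same direction as it crosses the disc. So, when the vertices of a disc slide along their edges towards the same side, the disc sweeps the tetrahedron strictly monotonically. It follows that discs of the same type are disjoint for any placement of the vertices that respects their order on the edges. A normal triangle is separated from the discs of other types by its own plane. Thus every such placement gives an embedded surface, normally isotopic to the original one.

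For a vertex $x$ of $\Sigma$, let $e(x)$ be the vector of the edge through $x$, directed towards the outside of $\Sigma$. Extend $e$ affinely over each flat triangle. By the preceding paragraph, $(x,\tau)\mapsto x+\tau e(x)$ embeds $\Sigma\times[-1/L,1/L]$ in $\M$. All vertices have rational coordinates with denominators at most $L$. So each flat triangle has area at least $1/L$. At $\tau=0$ the Jacobian of the embedding is, up to a normalization by this area, a convex combination of three nonzero determinants of the same sign, each of modulus at least $1/L$. After increasing $L$, the differential of the embedding and its inverse are therefore bounded by $L$.

The graph of $\Sigma$ is a maximal planar graph with $n\leq L$ vertices. By \cite{FPP}, it has a straight-line drawing with vertices on an integer grid of size $O(n)$. This maps $\Sigma$ minus one triangle piecewise affinely onto a lattice triangle. Mapping the remaining triangle onto a second copy of it, we identify $\Sigma$ with a doubled triangle, and hence with $\Sph^2$, with differentials bounded by $L$ in both directions. We have thus obtained an embedding
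$$
\psi:\Sph^2\times[-1,1]\to\M,\qquad|\nabla\psi|+|(\nabla\psi)^{-1}|\leq L.
$$

{\em Step }3. {\em A ball.} We work in $\Sph^3$ with the spherical metric, which is equivalent to the Euclidean one on $B_{10}$. Let $Z:=\psi(\Sph^2\times]-1,1[)$. Let $K_-\ni0$ and $K_+\ni\infty$ be the two components of $\Sph^3\setminus Z$, with $K_\pm$ adjacent to $\psi(\Sph^2\times\{\pm1\})$. By Lemma \ref{Top}, $O_{j+1}\subset K_-$ and $K_-\cup Z\subset O_j$.

Let $q:\Sph^3\to\Sph^3$ send $K_\pm$ to the poles $P_\pm$, and $\psi(\vartheta,\tau)$ to the point of latitude $\pi\tau/2$ on the meridian $\vartheta$. This map is $L$-Lipschitz. It is a homeomorphism from $Z$ onto $\Sph^3\setminus\{P_-,P_+\}$, and $|\nabla q^{-1}(y)|\leq L/\dist(y,\{P_-,P_+\})$.

Fix, independently of $j$, a point $P_0$ of the equator and a diffeomorphism $\Theta$ of $\Sph^3$ which exchanges $P_-$ and $P_0$ and is the identity near $P_+$. Put $b:=q^{-1}(P_0)$ and
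$$
f:=q^{-1}\circ\Theta\circ q\hbox{ on }Z\setminus\{b\},\qquad f:=\id\hbox{ on }K_+.
$$
Then $f$ is a homeomorphism of $\Sph^3\setminus(K_-\cup\{b\})$. Up to a factor $L$, $\dist(z,K_-)$ is comparable to $\dist(q(z),P_-)$, as one sees by following a meridian, and $\dist(z,b)$ is comparable to $\dist(q(z),P_0)$. So $f$ and $f^{-1}$ exchange the distances to $K_-$ and to $b$, up to a factor $L$. Moreover,
\begin{equation}\label{tame}
|\nabla f^{\pm1}(z)|\leq L/\dist(z,K_-\cup\{b\}).
\end{equation}

Choose $r\geq1/L$ so small that $B(b,2r)$ and $f^{-1}(B(b,2r)\setminus\{b\})$ lie in $Z$. Let $\Delta$ be the open round ball $\Sph^3\setminus\overline{B(b,r)}$. Applying (\ref{tame}) near a point at distance $r/2$ from $b$, we see that $f(B(b,r)\setminus\{b\})$ contains a ball $B(b',r')$ with $r'\geq1/L$. In particular $\dist(b,b')\geq1/L$.

There is an $L$-bi-Lipschitz homeomorphism $\Theta'$ of $\Sph^3$ which is the identity on $B(b,1/L)$ and maps $\Sph^3\setminus B(b',r')$ into $B(b,r)$. To construct it, conjugate by a M\"obius map fixing $b$ and sending $b'$ to the antipode of $b$, and push along the meridians. Define
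$$
\varphi:=f^{-1}\circ\Theta'\circ f\hbox{ on }\Delta\setminus K_-,\qquad\varphi:=\id\hbox{ on }K_-.
$$
Since $f(\Delta\setminus K_-)$ misses $B(b',r')$, the map $\Theta'\circ f$ sends $\Delta\setminus K_-$ into $B(b,r)\setminus\{b\}$. Hence $\varphi$ is well defined and injective, with values in $K_-\cup Z\subset O_j$. It is the identity within distance $1/L$ of $K_-$. At the other points $z\in\Delta$, each of $z$, $f(z)$, $\Theta'(f(z))$ and $\varphi(z)$ is at distance at least $1/L$ from $K_-\cup\{b\}$. So (\ref{tame}) gives $|\nabla\varphi|+|(\nabla\varphi)^{-1}|\leq L$.

Finally, compose $\varphi$ with a radial $L$-bi-Lipschitz map of $B_1$ onto $\Delta$ that sends $B_{1/2}$ onto $\Sph^3\setminus\overline{B(b,3r/2)}$. This last set contains $K_-$, so the composition satisfies (\ref{balls}).
\end{proof}

\noindent{\em Proof of Proposition {\rm\ref{P3}}.} By Lemmas \ref{Spheres}, \ref{Balls} and \ref{Red}, it suffices to check (S). We use the inverse of $v$, as in \cite{Ball81,Sverak}. On the shell $\mathcal S:=\{3<|y|<4\}$ the degree of $v$ is $1$, because $|v-\id|\leq\frac12$. Since $p>3$ and $\det\nabla v>0$ a.e., the area and degree formulas \cite[Chapter 5]{FG} show that a.e. $y\in\mathcal S$ has exactly one preimage $\bar v(y)$. For $\zeta\in C_c^\infty(\mathcal S)$, Piola's identity gives
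\begin{align*}
\int\bar v_i\,\partial_k\zeta\,dy&=\int_Ax_i\,(\partial_k\zeta)(v)\det\nabla v\,dx=\int_Ax_i\sum_l(\cof\nabla v)_{kl}\,\partial_l(\zeta\circ v)dx\\
&=-\int_A(\cof\nabla v)_{ki}\,\zeta(v)dx=-\int\big((\nabla v)^{-1}\big)_{ik}(\bar v(y))\,\zeta(y)dy.
\end{align*}
So $\nabla\bar v=(\nabla v)^{-1}\circ\bar v$, and by (C$_2$)
$$
\int_{\mathcal S}|\nabla\bar v|^2dy\leq\int_A\frac{|\cof\nabla v|^2}{\det\nabla v}dx<+\infty.
$$
Choose $r\in\Lambda_j$ such that the restriction of $\bar v$ to $\partial B_r$ belongs to $W^{1,2}$ and satisfies $v(\bar v(y))=y$ a.e. It then takes its values in $\Gamma_j$. As in \cite{SU}, let $\bar v_\delta(y)$ be its mean over the spherical cap of center $y$ and radius $\delta$. The map $\bar v_\delta$ is continuous. By Poincar\'e's inequality in dimension two, $\dist(\bar v_\delta(y),\Gamma_j)^2$ is at most $C$ times the Dirichlet integral of $\bar v$ over the cap, which tends to $0$ uniformly in $y$. Since $|\bar v_\delta(y)-y|\leq\frac12+\delta<|y|$, the degree of $\bar v_\delta$ about the origin is $1$. This proves (S).\hfill$\square$

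\section{Proof of Theorem \ref{TA}}

{\em Step }1. {\em Upper bound.} Consider a map which is a rescaled copy of some element of $\A_0$ on each of countably many disjoint open sets, with diameters tending to zero, and is the identity elsewhere. It is a uniform limit of homeomorphisms: approximate it on finitely many of the sets and use the identity on the others. Consequently Lemma \ref{Zprop} holds for $\Z_p^\A W$.

In the proof of Proposition \ref{Recovery}, take $h\in\A_0(B_1)$. Then $u_\eta=u\circ h_\eta$, where $h_\eta:\Omega\to\Omega$ is a uniform limit of homeomorphisms of $\Omega$. Thus $u_\eta\in\A_g$ if $u\in\A_g$, and the upper bound follows.

{\em Step }2. {\em Property {\rm(S)}.} For the lower bound we repeat the proof of Theorem \ref{Central}. The maps $v_n$ are now locally uniform limits of continuous injective maps. We must show that the fillings in the proof of Proposition \ref{Cutoff} exist, and that $w_n\in\A_0(D)$.

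Fix a large $n$ and let $v_n^i\to v_n$ be such injective approximations. For large $i$, the lifting (\ref{lift}) applies to $v_n^i$ too. So in each cube $Q$ we obtain maps $v^i$ on $A$, with $|v^i-\id|<1$, which converge to the map $v$ of (\ref{vQ}) uniformly on $A$ and uniformly in $Q$. They are injective. Indeed, two points with the same image under the lift lie in a ball on which $\iota$ is injective, and (\ref{lift}) then shows that they coincide.

Let $r$ be the midpoint of $\Lambda_j$. By degree theory, $\partial B_r\subset v^i(A)$. The restriction of $(v^i)^{-1}$ to $\partial B_r$ is continuous and has degree $1$ about the origin. For large $i$ it takes its values in $\Gamma_j$. So $v$ satisfies (S). Lemmas \ref{Spheres}, \ref{Balls} and \ref{Red} now provide the fillings $H$, with a uniform energy bound, and hence $w_n$.

{\em Step }3. {\em Approximation of $w_n$.} Let $\Psi(y):=\lambda(\min\{1,(|y|-3)_+\})y$. This map is Lipschitz, and injective on $\{|y|>3\}$. Fix $j\geq2$. In each cube, let $\beta:=\varphi_j(\overline B_{1/2})$, so that $O_{j+1}\subset\beta\subset O_j$. Then $H=\Psi\circ v\circ G_j^{-1}$ outside $G_j(\beta)$, and $|H|\leq4\lambda(1/j)$ on $G_j(\beta)$.

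For $i$ large, independently of the cube, we have $|v^i|>3$ on $B_{10}\setminus{\rm int}\,\beta$ and $|v^i|<3+2/j$ on $\partial\beta$. So $H^i:=\Psi\circ v^i\circ G_j^{-1}$ embeds a neighborhood of $B_{10}\setminus{\rm int}\,G_j(\beta)$. It maps the bicollared sphere $G_j(\partial\beta)$ into the ball of radius $4\lambda(2/j)$. By the generalized Schoenflies theorem \cite{Brown}, a bicollared sphere in $\RR^3$ bounds a closed topological ball. Hence we can redefine $H^i$ on $G_j(\beta)$ so that it becomes an embedding of $B_{10}$. It equals $v^i$ outside $B_9$, and
$$
\sup|H^i-H|\leq C\big(\sup|v^i-v|+\lambda(2/j)\big).
$$

Using $v^i_n$ and the $H^i$ in Step 3 of the proof of Proposition \ref{Cutoff}, we get a continuous, locally injective map $w_n^i:D\to D$ which extends continuously by the identity to $\partial D$. It is a proper local homeomorphism of degree one of the connected set $D$, hence a homeomorphism. As $j\to+\infty$, with $i=i(j)$ large enough, $w_n^i\to w_n$ uniformly. Thus $w_n\in\A_0(D)$, and the lower bound follows as in Theorem \ref{Central}.

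{\em Step }4. {\em Existence.} Since $p>3$, weak convergence implies uniform convergence, so $\A_g$ is sequentially weakly closed. If $W$ is $W^{1,p}$-quasiconvex, then $W=\Z_pW\leq\Z_p^\A W\leq W$. So $I$ is sequentially weakly lower semicontinuous on $\A_g$, and the direct method applies.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{AM08} {\sc Anza Hafsa, O., Mandallena, J.-P.}: {\em Relaxation theorems in nonlinear elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 25}, 135-148 (2008)
\bibitem{AM12} {\sc Anza Hafsa, O., Mandallena, J.-P.}: {\em Relaxation and 3d-2d passage theorems in hyperelasticity}, arXiv:1101.1184
\bibitem{AFGKK} {\sc Astala, K., Faraco, D., Guerra, A., Koski, A., Kristensen, J.}: {\em Lower semicontinuity, Stoilow factorization and principal maps}, arXiv:2401.16138
\bibitem{Ball81} {\sc Ball, J. M.}: {\em Global invertibility of Sobolev functions and the interpenetration of matter}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 88}, 315-328 (1981)
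\bibitem{Ball02} {\sc Ball, J. M.}: {\em Some open problems in elasticity}, in: Geometry, Mechanics, and Dynamics, 3-59, Springer, New York (2002)
\bibitem{BM} {\sc Ball, J. M., Murat, F.}: {\em $W^{1,p}$-quasiconvexity and variational problems for multiple integrals}, J. Funct. Anal. {\bf 58}, 225-253 (1984)
\bibitem{BKa} {\sc Bene\v{s}ov\'a, B., Kampschulte, M.}: {\em Gradient Young measures generated by quasiconformal maps in the plane}, arXiv:1409.1552
\bibitem{BKr} {\sc Bene\v{s}ov\'a, B., Kru\v{z}\'ik, M.}: {\em Characterization of gradient Young measures generated by homeomorphisms in the plane}, arXiv:1308.3377
\bibitem{Brown} {\sc Brown, M.}: {\em A proof of the generalized Schoenflies theorem}, Bull. Amer. Math. Soc. {\bf 66}, 74-76 (1960)
\bibitem{CD} {\sc Conti, S., Dolzmann, G.}: {\em On the theory of relaxation in nonlinear elasticity with constraints on the determinant}, Arch. Ration. Mech. Anal. {\bf 217}, 413-437 (2015)
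\bibitem{EM} {\sc Eliashberg, Y., Mishachev, N.}: Introduction to the $h$-principle, Amer. Math. Soc., Providence (2002)
\bibitem{FG} {\sc Fonseca, I., Gangbo, W.}: Degree theory in analysis and applications, Oxford Univ. Press (1995)
\bibitem{FM} {\sc Fonseca, I., M\"uller, S.}: {\em Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. {\bf 23}, 1081-1098 (1992)
\bibitem{FPP} {\sc de Fraysseix, H., Pach, J., Pollack, R.}: {\em How to draw a planar graph on a grid}, Combinatorica {\bf 10}, 41-51 (1990)
\bibitem{HLP} {\sc Hass, J., Lagarias, J. C., Pippenger, N.}: {\em The computational complexity of knot and link problems}, J. ACM {\bf 46}, 185-211 (1999)
\bibitem{Hempel} {\sc Hempel, J.}: 3-manifolds, Princeton Univ. Press (1976)
\bibitem{Hirsch} {\sc Hirsch, M. W.}: {\em Immersions of manifolds}, Trans. Amer. Math. Soc. {\bf 93}, 242-276 (1959)
\bibitem{KO} {\sc Kangasniemi, I., Onninen, J.}: {\em Fibers of monotone maps of finite distortion}, arXiv:2201.03995
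\bibitem{Kirby} {\sc Kirby, R. C.}: {\em Stable homeomorphisms and the annulus conjecture}, Ann. of Math. {\bf 89}, 575-582 (1969)
\bibitem{KRW} {\sc Koumatos, K., Rindler, F., Wiedemann, E.}: {\em Differential inclusions and Young measures involving prescribed Jacobians}, SIAM J. Math. Anal. {\bf 47}, 1169-1195 (2015)
\bibitem{Matveev} {\sc Matveev, S.}: Algorithmic topology and classification of 3-manifolds, 2nd ed., Springer, Berlin (2007)
\bibitem{SU} {\sc Schoen, R., Uhlenbeck, K.}: {\em Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. {\bf 18}, 253-268 (1983)
\bibitem{Schubert} {\sc Schubert, H.}: {\em Bestimmung der Primfaktorzerlegung von Verkettungen}, Math. Z. {\bf 76}, 116-148 (1961)
\bibitem{Sullivan} {\sc Sullivan, D.}: {\em Hyperbolic geometry and homeomorphisms}, in: Geometric Topology, 543-555, Academic Press, New York (1979)
\bibitem{Sverak} {\sc \v{S}ver\'ak, V.}: {\em Regularity properties of deformations with finite energy}, Arch. Ration. Mech. Anal. {\bf 100}, 105-127 (1988)
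\bibitem{VG} {\sc Vodop'yanov, S. K., Gol'dshtein, V. M.}: {\em Quasiconformal mappings and spaces of functions with generalized first derivatives}, Siberian Math. J. {\bf 17}, 399-411 (1976)
\end{thebibliography}
\end{document}
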